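# Fontaine–Laffaille theory in arbitrary weight, up to a logarithmic error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Galois stable lattices in a semistable representation correspond to the *balanced norms* on its filtered $(\varphi,N)$-module, up to an error that is logarithmic in the Hodge–Tate weights and the ramification index. There is no restriction on the prime, the weights or the base field. We then compute the lattice $M_{\rm st}(T)$ to the same precision and obtain a new inequality between its Newton and Hodge polygons.

## 1. Introduction

Fix a perfect field $k$ of characteristic $p$ and a totally ramified extension $K$ of $K_0=W(k)[1/p]$ of degree $e$. Let $V$ be a $d$-dimensional semistable $\mathrm{Gal}_K$-representation with Hodge–Tate weights in $[0,w]$, where $w\ge1$, and put $D=D_{\rm st}(V)$. If $V$ is crystalline, $e=1$ and $w<p-1$, the stable lattices in $V$ correspond to the strongly divisible lattices in $D$ [FL]. In general they are classified by (log) prismatic $F$-crystals, by work of Bhatt–Scholze [BS], Du–Liu [DL] and Yao [Yao]. These are modules over large rings with descent data, and the classification does not say how to find them from $D$. Our goal is to describe the lattices by linear algebra on $D$ itself.

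Throughout, we put
$$\lambda=1+\log_p(ew),$$
and the constants implicit in $O(\cdot)$ **depend only on $d$**. Norms are written additively, a lattice is identified with its norm, and $\operatorname{dist}(\alpha,\beta)=\sup|\alpha-\beta|$. A stable lattice $T\subset V$ defines a norm $\alpha_T$ on $D$: the number $\alpha_T(x)$ is the least Gauss valuation of the periods of $x$ in a basis of $T$ (§2.3). A norm $\alpha$ on $D$ is *balanced* if $\alpha\circ\varphi$, $\alpha\circ\varphi^{-1}$ and the Hodge filtration satisfy a semistability condition on the reduction of $(D,\alpha)$ (Definition 2.1). This condition involves no period rings.

**Theorem 1.1.** *Let $T,T'$ denote stable lattices in $V$.*

1. *We have $\operatorname{dist}(\alpha_T,\alpha_{T'})=\operatorname{dist}(T,T')+O(\lambda)$.*
2. *Each $\alpha_T$ is within $O(\lambda)$ of a balanced norm $\alpha$, and $\alpha(Nx)\ge\alpha(x)-O(\lambda)$ for all $x$.*
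3. *If $\alpha$ is balanced and $\alpha(Nx)\ge\alpha(x)-b$ for all $x$, with $b\ge0$, then $\alpha$ is within $O(\lambda+b)$ of some $\alpha_T$.*

The main input is an integral form of the comparison isomorphism. Let $H_1$ be the completion of $\operatorname{Frac}A_{\inf}$ for the Gauss valuation that defines $B^+_{\max}$.

**Theorem 1.2.** *The period isomorphism $D\otimes_{K_0}H_1\cong T\otimes_{\mathbb Z_p}H_1$ is an isometry up to $O(\lambda)$, for the norms induced by $\alpha_T$ and $T$.*

The usual integral comparison inverts $t^w$, and so loses a power of $p$ that is linear in $w$. The two theorems determine the size of the periods of an arbitrary semistable lattice up to a logarithmic term. Exact formulas are known in the CM case [Col].

Next we consider the $F$-crystal $M_{\rm st}(T)\subset D$ of [Liu2, Yao]. Theorem 5.1 computes it up to $O(\lambda)$ as the solution of a convex minimization problem. We also prove the following inequality.

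**Theorem 1.3.** *Let $w_1\le\dots\le w_d$ be the Hodge–Tate weights. Fix $0<j<d$, and put $r=w_{j+1}-w_j$ and $q=\max(p,3)$. At the abscissa $j$, let $s$ and $a$ be the heights of the Newton and Hodge polygons of $M_{\rm st}(T)$ above the Hodge–Tate polygon. Then*
$$a\ \ge\ \min(s,\ r/q-s)-O(\lambda).$$

Mazur's inequality gives $a\le s$, so $a=s+O(\lambda)$ whenever $s\le r/2q$. If $a=0$, as in the setting of Mazur's theorem, then $s$ avoids the interval between $O(\lambda)$ and $r/q-O(\lambda)$. This resembles the theorem of Drinfeld–Kedlaya [DK] on gaps between slopes in families. It obstructs the lifting of $F$-crystals.

**Corollary 1.4.** *Let $s=\lfloor r/2q\rfloor\geq1$, and let $M$ be the $F$-crystal with $\varphi x_1=p^sx_1+x_2$ and $\varphi x_2=p^rx_1$. If $M\cong M_{\rm st}(T)$ with weights in $[0,r]$, then $1+\log_p(er)\ge cs$ for an absolute constant $c>0$. For fixed $p$, the ramification index must therefore be exponential in $r$.*

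Let us outline the proofs. The Galois action bounds the connection on the Breuil–Kisin module of $T$. The theorem of Dwork–Robba [DR] then bounds all its divided powers with only a logarithmic loss, and this gives Theorem 1.2. The Gauss valuations of periods are concave in the radius, with corners forced by the Hodge filtration. Theorem 1.2 converts this into a minimum principle on the building of $D$, from which we deduce Theorem 1.1.

Our model is Laffaille's theorem [Laf] and its interpretation on buildings by Cornut [Cor]. The use of Hodge–Pink lattices follows [Kis, GL]. Earlier results in large weight include explicit families in dimension two [BLZ, BL], logarithmic ramification bounds [CL], and constraints on reductions modulo $p$ [BGK].

**Remark 1.5.** Theorem 1.1 is a correspondence up to bounded distance, not an equivalence of categories. In particular, it does not determine $T/p$.

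**Notations.** Valuations are normalized by $v(p)=1$, and $\mathbb Q_p(-1)$ has weight $1$. We fix a uniformizer $\varpi$ with Eisenstein polynomial $E$. We embed $\mathfrak S=W(k)[[u]]$ in $A=A_{\inf}$ by $u\mapsto[\varpi^\flat]$, and put $\mu=[\epsilon]-1$ and $t=\log[\epsilon]$. For $g\in\mathrm{Gal}_K$ we have $g(u)=[\epsilon]^{c(g)}u$. The cocycle $c$ takes every value in $\mathbb Z_p$, because the polynomials $X^{p^n}-\varpi$ are irreducible. We write $\mathcal O$ for the ring of analytic functions on the open unit disc over $K_0$, and $t_H=t_N$ for the sum of the weights.

## 2. Norms and periods

In this section we recall the facts we need and define balanced norms.

### 2.1. Norms

A norm on a finite-dimensional space over a complete valued field is a function $\alpha$ that admits an *orthogonal basis*: $\alpha(\sum c_ix_i)=\min(v(c_i)+\alpha(x_i))$. Over a discretely valued field, every ultrametric norm has one. Norms extend to tensor products, exterior powers and larger fields, and we keep the same letter for the extension.

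Two norms $\alpha,\beta$ have a common orthogonal basis. The numbers $\beta(x_i)-\alpha(x_i)$ are their *elementary divisors*. When listed in increasing order, they move by at most $c$ if one norm moves by at most $c$. Their Euclidean length $d_2(\alpha,\beta)$ makes the set of norms on $D$ a complete CAT(0) space. Geodesics are given by linear interpolation in a common orthogonal basis [BT].

The reduction $\operatorname{gr}_\alpha D$ is a graded vector space over $\operatorname{gr}K_0=k[\bar p^{\pm1}]$. Write $\operatorname{in}(x)$ for the leading term of $x$. A second norm $\beta$ defines a decreasing filtration on $\operatorname{gr}_\alpha D$, in which $\operatorname{in}(x_i)$ has weight $\beta(x_i)-\alpha(x_i)$. For a graded subspace or quotient $U$, let $\deg_\beta U$ be the sum of the jumps of the induced filtration. Gaussian elimination gives two facts.

* **(N1)** Given a graded subspace $U$, the common orthogonal basis can be chosen so that part of it reduces to a basis of $U$.
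* **(N2)** If $\delta$ spans $\det W$ for a subspace $W\subset D$, then its norm is concave along the geodesic from $\alpha$ to $\beta$, with initial derivative $\deg_\beta(\operatorname{gr}W)$.

### 2.2. Gauss valuations

For $\tau>0$ put $v_\tau(\sum p^i[a_i])=\min(i+\tau v(a_i))$. This is a valuation on $A[1/p]$, and $v_\tau\circ\varphi=v_{p\tau}$; see [FF, Ch. 1]. Let $B_\tau^+$ and $H_\tau$ be the completions of $A[1/p]$ and of its fraction field, and let $B^+=\bigcap B^+_\tau$. On $\mathcal O\subset B^+$, the valuation $v_\tau$ is the Gauss valuation with $v_\tau(u)=\tau/e$. We have
$$v_\tau(E)=\min(\tau,1),\qquad v_\tau(\mu)\ge\min(\tau,1),\qquad v_\tau(\varphi^{-1}\mu)\le\tfrac{\tau}{p-1},\qquad v_1(t)=\tfrac p{p-1}.$$
The ring $B_1^+=B^+_{\max}$ embeds in $B_{\rm dR}^+$, and $B_1^+\cap EB_{\rm dR}^+=EB_1^+$.

The graded ring of $B_\tau^+$ is $\mathcal G=\operatorname{gr}(\mathcal O_{C^\flat})[\bar p^{\pm1}]$. We call $v(a)\geq0$ the *exponent* of a monomial $\bar a\bar p^{\,i}$. Let $\nu$ be a norm on a $\mathbb Q_p$-space $V'$, write $\nu_\tau$ for its extension to $V'\otimes H_\tau$, and let $0\ne f\in V'\otimes B^+$.

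On compact intervals, $\tau\mapsto\nu_\tau(f)$ is a minimum of finitely many affine functions, one for each monomial. It is therefore concave and nondecreasing. Its right derivative is the smallest exponent in $\operatorname{in}_\tau(f)$, and the component with that exponent is the leading term just to the right of $\tau$. The same holds on the left with the largest exponent.

### 2.3. Periods and Breuil–Kisin modules

Normalize $B_{\rm st}$ by $N(\log u)=1$, and embed it in $B_{\rm dR}$ by $\log u\mapsto\log(u/\varpi)$. Define
$$\Pi(x)=\exp(-\log u\cdot N)\,x\qquad(x\in D\subset V\otimes B_{\rm st}).$$
The map $\Pi$ commutes with $\varphi$, and $g\circ\Pi=\Pi\circ\exp(-c(g)tN)$ on $D$.

We use the following standard properties of the Breuil–Kisin module $\mathfrak M$ of $T$; see [Kis, §§1.2, 1.3, 2.1], [Liu1, §3.2] and [Yao, §§3–5].

* $\mathfrak M\subset T\otimes A$ is a free $\varphi$-stable $\mathfrak S$-module of rank $d$. Its Frobenius matrix $X$ is invertible over $\mathfrak S[1/E]$ and has elementary divisors $E^{w_i}$ along $E=0$.
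* $\mathfrak M\otimes_{\mathfrak S}A\subset T\otimes A$ is $\mathrm{Gal}_K$-stable and contains $(\varphi^{-1}\mu)^w\,T\otimes A$.
* $\Pi(D)\subset\mathfrak M\otimes\mathcal O$, and reduction modulo $u$ identifies $D$ with $(\mathfrak M/u)[1/p]$.

As in [Yao], put $M_{\rm st}(T)=\mathfrak M/u\subset D$. The lattice of [Liu2] is its image under $\varphi$ and has the same polygons. Since $\Pi(D)\subset V\otimes B^+$, we can define
$$\alpha_T(x)=\nu_1(\Pi x),\qquad\nu\text{ the norm of }T.$$

Fix a basis of $\mathfrak M$ and the resulting basis of $D$. Then $\Pi$ has a matrix $Y=\sum Y_mu^m\in M_d(\mathcal O)$ with
$$X\varphi(Y)=YX(0),\qquad Y_0=1.\tag{2.1}$$
Thus $Y$ is the limit of $X\varphi(X)\cdots\varphi^n(X)$, multiplied on the right by the inverse of its value at $u=0$. In particular,
$$v_\tau(\det Y)=t_H\sum_{i\ge0}\big(\min(p^i\tau,1)-1\big).\tag{2.2}$$
We write $n_\tau(x)=v_\tau(Yx)$. This is a norm on $D\otimes H_\tau$, and it induces norms on the exterior powers of that space.

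### 2.4. Balanced norms

Give $R=K_0[u]$ the valuation $v_1$. The *Hodge–Pink lattice* of $D$ is
$$\Lambda=\big\{x\in D\otimes R[1/E]\ :\ \exp(-N\log(u/\varpi))\,x\in\operatorname{Fil}^0\big(D_K\otimes_K K((u-\varpi))\big)\big\}.$$
It satisfies $\Pi(\Lambda)\subset V\otimes B^+_{\rm dR}$ and lies between $D\otimes R$ and $D\otimes E^{-w}R$.

Let $P=E^{-w}R/R$, with the quotient norm. Euclidean division splits $E^{-w}R\to P$ orthogonally, so $\operatorname{gr}P=\bar E^{-w}\operatorname{gr}R/\operatorname{gr}R$. Here $\bar E=\operatorname{in}(E)=\bar u^e+\operatorname{in}(E(0))$ is prime in the graded principal ideal domain $\operatorname{gr}R=k[\bar p^{\pm1}][\bar u]$.

Put $\Lambda_0=\Lambda/(D\otimes R)$. This is a $K_0$-subspace of $D\otimes P$ of dimension $et_H$. For a norm $\beta$ on $D$ and a graded subspace $U\subset\operatorname{gr}_\beta D$, define
$$\deg_\Lambda U=\tfrac1e\dim\big(\operatorname{gr}\Lambda_0\cap(U\otimes\operatorname{gr}P)\big),\qquad \deg_\Lambda(\operatorname{gr}_\beta D/U)=t_H-\deg_\Lambda U.$$
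If $K=K_0$ and $N=0$, this is the degree for the filtration induced by $\operatorname{Fil}^\bullet D$.

**Definition 2.1.** A norm $\beta$ is *balanced between* $\beta_+$ and $\beta_-$ if
$$\frac1{p-1}\deg_{\beta_+}U+\frac p{p-1}\deg_{\beta_-}U+\deg_\Lambda U\le0\tag{2.3}$$
for every graded subspace $U\subset\operatorname{gr}_\beta D$, with equality for the whole space. A norm $\alpha$ is *balanced* if it is balanced between $\alpha\circ\varphi$ and $\alpha\circ\varphi^{-1}$.

On graded quotients, the left side of (2.3) is then nonnegative.

**Example 2.2.** Let $K=\mathbb Q_p$ and $N=0$. Let $D$ have weights $0,r$, with $\varphi x_1=p^rx_0$, $\varphi x_0=a_px_0-x_1$ and $\operatorname{Fil}^r=\mathbb Q_px_1$, where $v(a_p)>0$. Take $x_0,x_1$ orthogonal, with
$$\alpha(x_0)=0,\qquad\alpha(x_1)=b=r-\min\Big(v(a_p),\frac r{p+1}\Big).$$
Relative to $\alpha$, the elementary divisors of $\alpha\circ\varphi$ are $b$ on $x_0-a_pp^{-r}x_1$ and $r-b$ on $x_1$. Those of $\alpha\circ\varphi^{-1}$ are $b-r$ on $x_0$ and $-b$ on $x_1$.

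The left side of (2.3) equals $(pr-(p+1)b)/(p-1)\le0$ on the line of $x_1$. On the line of $x_0$ it equals $0$ if $v(a_p)>r/(p+1)$, and $b-r$ otherwise. On any other line it is negative. So $\alpha$ is balanced, and its shape changes at Gouvêa's bound $r/(p+1)$ [Gou].

## 3. The integral comparison

In this section we prove Theorem 1.2. Put $\partial=u\,d/du$. We need the following form of the theorem of Dwork–Robba ([DR]; see also [Ked, §18.2]).

**Theorem 3.1.** *Let $G$ be a $d\times d$ matrix over the completion of $K_0(u)$ for $v_\tau$. Suppose that $\partial Z=GZ$ has a fundamental solution on the generic disc $|u-u_0|<|u_0|$. Define $G_j$ by $\binom\partial jZ=G_jZ$. Then, for $j\ge1$,*
$$v_\tau(G_j)\ge-(d-1)\big(\log_pj+\max(0,-v_\tau(G))\big).$$

**Proposition 3.2.** *Let $\tau\ge1/pw$. Then $v_\tau(Y_mu^mY^{-1})\ge-O(\lambda)$ for all $m$. Consequently, the norm $n_\tau$ on $D\otimes H_\tau$ is within $O(\lambda)$ of the base change of its restriction to $D$.*

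*Proof. Step 1: a crude bound.* In the limit formula for $Y$, the successive differences have valuations at least $p^n\tau/e-(n+1)w$ for $n\geq0$. So $v_\tau(Y-1)>0$ when $\tau\ge2ew$, and the first assertion is clear in that range.

Assume $\tau\le2ew$. By (2.1) we have $v_\tau(Y^{\pm1})\ge v_{p\tau}(Y^{\pm1})-w$. Put $L=w\lambda$. Iterating, at $\tau$ and at $\tau/2$, gives
$$v_\tau(Y^{\pm1})\ge-O(L),\qquad v_\tau(Y_mu^m)\ge\frac m{2epw}-O(L).\tag{3.1}$$
Also $v_\tau(t)=O(\lambda)$, because $\varphi(t)=pt$.

*Step 2: the connection is bounded.* For $c\in\mathbb Z_p$ set
$$F(c)=Y([\epsilon]^cu)\exp(ctN)\,Y(u)^{-1}.$$
If $c=c(g)$, then $F(c)^{-1}$ is the matrix of $g$ on $\mathfrak M\otimes A$. Hence $F(c)\in\mathrm{GL}_d(A)$ for every $c$. The case $c=1$ shows that $\exp(tN)$, and therefore $N$, has valuation at least $-O(L)$.

The Mahler coefficients $F_j$ of $F$ satisfy $v_\tau(F_j)\ge0$. To bound them for large $j$, write
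$$F(c)=\sum_{m\ge0}\sum_{i<d}Y_mu^m(\exp(tN)-1)^iY^{-1}\cdot[\epsilon]^{mc}\binom ci.$$
The $j$-th Mahler coefficient of $z^c\binom ci$ is $\binom jiz^i(z-1)^{j-i}$. Hence also $v_\tau(F_j)\ge(j-d)/pw-O(L)$.

We may therefore differentiate the Mahler series at $c=0$. With $G=(\partial Y+YN)Y^{-1}$, we obtain
$$tG=\sum_{j\ge1}(-1)^{j-1}F_j/j.$$
The terms with $j$ beyond some bound $O(pwL)$ are integral. The others have valuation at least $-\log_pj\geq-O(\lambda)$. Thus $v_\tau(G)\ge-O(\lambda)$.

*Step 3: isolating a monomial.* The matrix $Z=Y\exp(N\log(u/u_0))$ is a fundamental solution of $\partial Z=GZ$ on the generic disc. Let $Q$ be an integer-valued polynomial of degree at most $J$. It is a $\mathbb Z$-linear combination of binomial polynomials, so Theorem 3.1 gives
$$v_\tau\Big(\sum_lY_lu^l\,Q(l+N)\,Y^{-1}\Big)\ge-O(\lambda+\log_pJ).\tag{3.2}$$

For $0\le m\le n$, put
$$f(x)=\binom xm\binom{n-x}{n-m},\qquad Q=1-(1-f^d)^d.$$
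For $0\le l\le n$ we have $f(l)=\delta_{lm}$. Since $N^d=0$, it follows that $Q(l+N)=\delta_{lm}$.

The $i$-th Taylor coefficient, at an integer, of an integer-valued polynomial of degree $J$ has valuation at least $-i\log_pJ$. This follows from $\binom xj=\pm\frac xj\prod_{0<a<j}(1-x/a)$. By (3.1), the terms of (3.2) with $l>n$ therefore have valuation at least $n/2epw-O(L+\log_pn)$.

Take $n$ to be a sufficiently large constant times $epwL$. Then these terms are integral, and $\log_p\deg Q=O(\lambda)$. This proves the first assertion for $m\le n$. For $m>n$ it follows from (3.1).

Finally, for $x\in D$ we have $n_\tau(x)=\min_mv_\tau(Y_mu^mx)$. The same minimum computes the base change of $n_\tau|_D$ to $H_\tau$, because linearly independent leading terms stay independent after extending the graded field. For $x\in D\otimes H_\tau$, the first assertion places this minimum between $v_\tau(Yx)-O(\lambda)$ and $v_\tau(Yx)$. ∎

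Let $n_\infty$ be the norm of $M_{\rm st}(T)$. The case $m=0$, together with (2.2) and Cramer's rule, gives
$$n_\tau=n_\infty+O(\lambda)\qquad(\tau\ge1).\tag{3.3}$$

*Proof of Theorem 1.2.* Define $J$ by $w\le p^J<pw$. For $0\le n\le J$ put
$$\Psi_n(x)=\varphi^{-n}(Y\varphi^nx)\in(B^+)^d.$$
This is $\Pi(x)$, written in the basis obtained by applying $\varphi^{-n}$ to the basis of $\mathfrak M$. We have $v_\tau(\Psi_nx)=n_{\tau/p^n}(\varphi^nx)$. By Proposition 3.2, the norm $v_1\circ\Psi_n$ on $D\otimes H_1$ is within $O(\lambda)$ of the base change of its restriction to $D$.

The matrix passing from $\Psi_n$ to $\Pi$ is integral, and its inverse has denominator $(\varphi^{-n-1}\mu)^w$. For $n=J$ this denominator has $v_1\le1$, which proves the theorem. ∎

That denominator is a unit in $B^+_{\rm dR}$, so we also have $\Psi_n(\Lambda)\subset(B_{\rm dR}^+)^d$.

## 4. Proof of the correspondence

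In this section we prove Theorem 1.1. Part (1) is immediate from Theorem 1.2, since extension of scalars preserves distances between norms.

### 4.1. A minimum principle

Let $(V',\nu)$ be a normed $\mathbb Q_p$-space, and let $\Psi:D\to V'\otimes B^+$ be a $K_0$-linear map that becomes an isomorphism over $H_1$. Assume that:

* $\Psi(\Lambda)\subset V'\otimes B^+_{\rm dR}$;
* $\nu_1\circ\Psi$ is within $c_0>0$ of the base change of a norm $\alpha_0$ on $D$.

For a norm $\beta$ on $D$, put
$$h_j(\beta,\tau)=\min_{0\ne\delta\in\wedge^jD}\big(\nu_\tau(\Psi\delta)-\beta(\delta)\big).$$
The minimum is attained on a wedge of vectors from any $\beta$-orthogonal basis. So $h_j(\cdot,\tau)$ is continuous and concave along geodesics. If $\eta_1\le\dots\le\eta_d$ are the elementary divisors of $\nu_1\circ\Psi$ relative to $\beta$ on $D\otimes H_1$, then $h_j(\beta,1)=\eta_1+\dots+\eta_j$.

**Lemma 4.1.** *Suppose that $\beta$ is balanced between $\beta_+$ and $\beta_-$, and that $\eta_{j+1}-\eta_j\ge2dc_0$. Then*
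$$h_j(\beta,1)\ge\frac{h_j(\beta_+,p)+p\,h_j(\beta_-,1/p)}{p+1}.$$
*If instead $\beta$ satisfies Definition 2.1 with the term in $\beta_+$ omitted, then $h_j(\beta,1)\ge h_j(\beta_-,1/p)$.*

*Proof.* Choose a common orthogonal basis $x_1,\dots,x_d$ for $\beta$ and $\alpha_0$, with $\alpha_0(x_i)-\beta(x_i)$ increasing. Let $I_0=\{1,\dots,j\}$. For any other subset $I$ of size $j$,
$$\nu_1(\Psi x_I)-\beta(x_I)\ge\sum_{i\in I}\eta_i-2jc_0>h_j(\beta,1).$$
So $x_{I_0}$ is the only basis wedge that attains the minimum.

Let $y=\operatorname{in}_1(\Psi x_{I_0})$, and let $Q$ be the quotient of $\operatorname{gr}_\beta D$ by the leading terms of $x_{j+1},\dots,x_d$. We obtain:

$(*)$ An element $\delta\in\wedge^jD\otimes H_1$ attains the minimum $h_j(\beta,1)$ exactly when $\operatorname{in}(\delta)$ has nonzero image $z\cdot\operatorname{in}(x_{I_0})$ in $\det Q\otimes\operatorname{gr}H_1$. In that case $\operatorname{in}_1(\Psi\delta)=zy$.

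Let $\gamma_{\min}$ and $\gamma_{\max}$ be the extreme exponents of $y$. By (N1), there are $\delta_\pm\in\wedge^jD$ whose leading terms generate $\det Q$ and which satisfy $\beta_\pm(\delta_\pm)-\beta(\delta_\pm)=\deg_{\beta_\pm}Q$. For these elements the scalar $z$ in $(*)$ lies in $\operatorname{gr}K_0$, so it has exponent $0$. Concavity of $\tau\mapsto\nu_\tau(\Psi\delta_\pm)$ gives
$$h_j(\beta_+,p)\le\nu_p(\Psi\delta_+)-\beta_+(\delta_+)\le h_j(\beta,1)+(p-1)\gamma_{\min}-\deg_{\beta_+}Q,\tag{4.1}$$
$$h_j(\beta_-,1/p)\le h_j(\beta,1)-\tfrac{p-1}p\gamma_{\max}-\deg_{\beta_-}Q.\tag{4.2}$$

Put $m=\deg_\Lambda Q$. The image of $\operatorname{gr}\Lambda$ in $Q\otimes\operatorname{gr}R[1/\bar E]$ is free over $\operatorname{gr}R$, with determinant generated by $\bar E^{-m}\det Q$. Lift a homogeneous basis to $\Lambda$, and let $\delta$ be the wedge of the lifts.

Then $\Psi\delta$ has coordinates in $B_1^+[1/E]\cap B_{\rm dR}^+=B_1^+$. By $(*)$, its leading term is a unit times $\bar E^{-m}y$. So $y=\bar E^my'$, where $y'$ has coordinates in $\mathcal G$. The two monomials of $\bar E$ have exponents $0$ and $1$. Hence
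$$\gamma_{\max}-\gamma_{\min}\ge m,\tag{4.3}$$
with equality exactly when $y'$ has a single exponent.

Add $\frac1{p-1}$ times (4.1) to $\frac p{p-1}$ times (4.2). Then (4.3) and the quotient form of (2.3) give the first claim. For the second, use (4.2) together with $\gamma_{\max}\ge m$, which holds because $\gamma_{\min}\geq0$. ∎

We will apply the lemma through the quantities
$$\tilde h_j=h_j+j(d-j)\,dc_0.$$
If $j\mapsto\tilde h_j(\beta,1)$ attains its minimum at some $0<j<d$, its second difference there is nonnegative. This is exactly the hypothesis $\eta_{j+1}-\eta_j\ge2dc_0$.

### 4.2. From lattices to balanced norms

Fix a generator $\omega$ of $\det\Lambda_0$, and put $\mathcal B(\beta)=-\beta(\omega)/e$, using the norm induced by $\beta$ on the exterior powers of $D\otimes P$. The function $\mathcal B$ is Lipschitz, and it is convex by (N2).

**Lemma 4.2.** *The function*
$$f(\beta)=\frac{d_2(\beta,\beta_+)^2+p\,d_2(\beta,\beta_-)^2}{2(p-1)}+\mathcal B(\beta)$$
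*has a unique minimizer, which is balanced between $\beta_+$ and $\beta_-$. If each $\beta_\pm$ moves by at most $\rho$ for $d_2$, so does the minimizer.*

*Proof.* The function is continuous and strongly convex on a complete CAT(0) space, so it has a unique minimizer $\beta$.

Given $U\subset\operatorname{gr}_\beta D$, choose an orthogonal basis part of which reduces to a basis of $U$. Increase $\beta$ by $z\ge0$ on that part. For small $z$, the resulting norm does not depend on the choice of basis. By (N1) and (N2), the derivative of $f$ at $z=0$ is minus the left side of (2.3). This gives the inequality. Equality for the whole space follows by also allowing $z<0$.

Let $\beta'$ be the minimizer for $\beta'_\pm$. Adding the strong convexity inequalities for the two functions gives
$$(p+1)\,d_2(\beta,\beta')^2\le\tfrac12(S_++pS_-),$$
where
$$S_\pm=d_2(\beta',\beta_\pm)^2+d_2(\beta,\beta'_\pm)^2-d_2(\beta,\beta_\pm)^2-d_2(\beta',\beta'_\pm)^2.$$
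The CAT(0) quadrilateral inequality gives $S_\pm\le2\rho\,d_2(\beta,\beta')$, which proves the last claim. ∎

*Proof of Theorem 1.1(2).* Take $\Psi=\Pi$ and let $\nu$ be the norm of $T$. By Theorem 1.2 we may take $c_0=O(\lambda)$. Since $\Pi$ commutes with $\varphi$,
$$h_j(\alpha\circ\varphi,p)=h_j(\alpha,1)=h_j(\alpha\circ\varphi^{-1},1/p).\tag{4.4}$$

Let $\Phi(\alpha)$ be the minimizer in Lemma 4.2 for $\beta_\pm=\alpha\circ\varphi^{\pm1}$. The map $\Phi$ is nonexpansive. The equality in (2.3), together with $t_N=t_H$, shows that $\Phi(\alpha)$ and $\alpha$ agree on $\det D$. Consider
$$\mathcal C=\{\alpha:\ h_d(\alpha,1)=0,\ \ \tilde h_j(\alpha,1)\ge0\text{ for all }j\}.$$
This set is closed and convex, and it contains $\alpha_T$ shifted by a constant. On $\mathcal C$ we have $\eta_1=h_1\ge-d^2c_0$ and $\eta_d=-h_{d-1}\le d^2c_0$. So $\mathcal C$ lies within $O(\lambda)$ of $\alpha_T$.

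We claim that $\Phi(\mathcal C)\subset\mathcal C$. Otherwise, for some $\alpha\in\mathcal C$, the minimum of $\tilde h_j(\Phi\alpha,1)$ is negative, and so is attained at some $0<j<d$. Lemma 4.1 and (4.4) then give $\tilde h_j(\Phi\alpha,1)\ge\tilde h_j(\alpha,1)\ge0$, a contradiction.

A nonexpansive self-map of a nonempty bounded closed convex subset of a complete CAT(0) space has a fixed point [Kir]. A fixed point of $\Phi$ in $\mathcal C$ is the required balanced norm.

It remains to bound $N$. The group $\mathrm{Gal}_K$ acts isometrically on $T\otimes H_1$, and $g$ acts on $D\otimes H_1$ by $\exp(-c(g)tN)\circ(1\otimes g)$. By Theorem 1.2, $\exp(tN)$ lowers $\alpha_T$ by at most $O(\lambda)$. Take its logarithm, which is a sum of fewer than $d$ terms, and use $v_1(t)\le2$. ∎

### 4.3. From balanced norms to lattices

*Proof of Theorem 1.1(3).* Define a norm on $V$ by $\nu(x)=\alpha(\Pi^{-1}x)$, where $\Pi^{-1}x\in D\otimes H_1$. The formula for the Galois action gives $\nu(gx)\ge\nu(x)-(d-1)b$. Hence
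$$T=\bigcap_gg\{\nu\ge0\}$$
is a stable lattice within $O(1+b)$ of $\nu$. By Theorem 1.2, §4.1 applies to $\Psi=\Pi$ and $\nu$, with $c_0=O(\lambda+b)$.

Let $\eta_i$ be the elementary divisors for $\beta=\alpha$. The definition of $\nu$ gives $\eta_d=0$. It suffices to show that $\eta_{j+1}-\eta_j<2dc_0$ for every $j$. Suppose that this fails for some $j$.

By (4.4), the conclusion of Lemma 4.1 is an equality. So both inequalities in (4.1) are equalities, as is (4.3). This has three consequences.

* We have $y=\bar E^m\bar a\,y_0$, with $\bar a\in\operatorname{gr}\mathcal O_{C^\flat}$ and $y_0\in\operatorname{gr}(\wedge^jV)\otimes_{\mathbb F_p}\bar k$ homogeneous.
* The function $\nu_\tau(\Pi\delta_+)$ is affine on $[1,p]$. Hence the component of $\operatorname{in}_1(\Pi\delta_+)$ with smallest exponent equals the component of $\operatorname{in}_p(\Pi\delta_+)$ with largest exponent.
* The element $\varphi\delta_+$ attains the minimum $h_j(\alpha,1)$. By $(*)$, $\varphi(\operatorname{in}_p(\Pi\delta_+))=\operatorname{in}_1(\Pi\varphi\delta_+)$ is a multiple of $y$.

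Together these show that the line spanned by $y_0$ is stable under the Frobenius of $\bar k$. So we may take $y_0\in\operatorname{gr}(\wedge^jV)$.

Choose a basis $z_1,\dots,z_d$ of $D\otimes H_1$ that is orthogonal for both norms and realizes the $\eta_i$. Then $y_0$ is proportional to $\operatorname{in}(\Pi z_1)\wedge\dots\wedge\operatorname{in}(\Pi z_j)$. The span of these $j$ leading terms is the kernel of $x\mapsto x\wedge y_0$, so it is defined over $\operatorname{gr}\mathbb Q_p$. It therefore contains $\operatorname{in}(x)$ for some $0\ne x\in V$.

Write $\Pi^{-1}x=\sum c_iz_i$. Then
$$\alpha(c_iz_i)=\nu_1(c_i\Pi z_i)-\eta_i.$$
For $i\le j$ this exceeds $\nu(x)$, because $\eta_i<0$. For $i>j$ it exceeds $\nu(x)$, because $\nu_1(c_i\Pi z_i)>\nu(x)$ and $\eta_i\le0$. Thus $\alpha(\Pi^{-1}x)>\nu(x)$, contrary to the definition of $\nu$. ∎

## 5. The lattice $M_{\rm st}(T)$

In this section we apply the same method to the Breuil–Kisin module in place of $T$.

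### 5.1. Computing $M_{\rm st}(T)$

Recall that $w\le p^J<pw$. Given a norm $\alpha$ on $D$, set $\beta_J=\alpha$, and let $\beta_0,\dots,\beta_{J-1}$ minimize
$$\sum_{n=0}^{J-1}p^n\Big(\frac p{2(p-1)}\,d_2(\beta_n,\beta_{n+1}\circ\varphi^{-1})^2+\mathcal B(\beta_n)\Big).$$
This function is continuous and strictly convex, with bounded sublevel sets. So it has a unique minimizer.

**Theorem 5.1.** *If $\operatorname{dist}(\alpha,\alpha_T)\le b$, then $M_{\rm st}(T)$ is within $O(\lambda+b)$ of $\beta_0$.*

*Proof.* As in Lemma 4.2, for $0<n<J$ the norm $\beta_n$ is balanced between $\beta_{n-1}\circ\varphi$ and $\beta_{n+1}\circ\varphi^{-1}$. The same holds for $n=0<J$, with the first term omitted.

Let $h_{n,j}$ denote $\tilde h_j(\beta_n,1)$ for the map $\Psi_n$, with a common constant $c_0=O(\lambda)$. By the proof of Theorem 1.2, $h_{J,j}=O(\lambda+b)$. On $\det D$, the equalities in (2.3) give $\beta_{n+1}-\beta_n=t_Hp^{-n-1}$. By (2.2), the norms $v_1\circ\Psi_n$ satisfy the same relation. So $h_{n,d}$ is independent of $n$.

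Choose $(n,j)$ minimizing $h_{n,j}$, with $n$ as large as possible. Suppose that $n<J$ and $0<j<d$. Lemma 4.1 bounds $h_{n,j}$ below by a weighted average of $h_{n\pm1,j}$, in which $h_{n+1,j}$ has positive weight. Then $(n+1,j)$ is also a minimizer, which is a contradiction.

Hence all $h_{n,j}\ge-O(\lambda+b)$. Since $h_{0,d}=O(\lambda+b)$, all elementary divisors of $n_1$ relative to $\beta_0$ are $O(\lambda+b)$. We conclude by (3.3). ∎

### 5.2. Newton and Hodge polygons

*Proof of Theorem 1.3.* We may assume that $k$ is algebraically closed. After replacing $T$ by a twist of $\wedge^jT$, we may also assume that $j=1$, $w_1=0$ and $w_2=r$. This changes $\lambda$ by $O(1)$. Now $a=v(X(0))$, and $s$ is the smallest slope. Suppose that
$$s-a>C\lambda,\qquad s+a<r/q-C\lambda.$$
We derive a contradiction when the constant $C$ is large.

The two smallest slopes have sum at least $r$. So $s$ has multiplicity one and is an integer. Choose $0\ne y\in D$ with $\varphi y=p^sy$. Put
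$$n'_\tau(x)=v_\tau(X^{-1}Yx)=n_{p\tau}(\varphi^{-1}x),\qquad a(\tau)=v_\tau(X),\qquad g(\tau)=n_\infty(y)-n_\tau(y).$$
Proposition 3.2 applies to both $n_\tau$ and $n'_\tau$ for $\tau\ge1/p^2$.

The function $a(\tau)$ is the minimum of $n_\tau-n'_\tau$. It is nondecreasing and lies in $[0,a]$. The function $g$ is convex and nonincreasing, with $g(1)=O(\lambda)$ by (3.3). Moreover,
$$(n_\tau-n'_\tau)(y)=s-g(\tau)+g(p\tau)\in[0,s].\tag{5.1}$$

Since $E^r$ divides $\wedge^2X$, we have
$$n_\tau(x\wedge y)\ge n'_\tau(x)+n'_\tau(y)+r\min(\tau,1).$$
If $x\in D$ and $n_\tau(x)-n_\tau(y)\notin\mathbb Z$, then $x$ and $y$ are orthogonal in $D$. Proposition 3.2 then gives $n_\tau(x\wedge y)\le n_\tau(x)+n_\tau(y)+O(\lambda)$. By continuity, there is a constant $C_1$ with the following property.

$(**)$ For $0\neq x\in D$, the function $n_\tau(x)-n_\tau(y)$ is a locally constant integer wherever $(n_\tau-n'_\tau)(x)+s<r\min(\tau,1)-C_1\lambda$.

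*Step 1: the range $\tau\ge\tau_1=1/p$.* Choose $x\in D$ on which $\varphi^{-1}$ lowers $n_\infty$ by exactly $a$. By (3.3), $n'_\tau$ is constant up to $O(\lambda)$ in this range. So $(n_\tau-n'_\tau)(x)\le a+O(\lambda)$, and $(**)$ shows that $n_\tau(x)-n_\tau(y)$ is constant. Hence
$$b:=(n_{\tau_1}-n'_{\tau_1})(y)-a(\tau_1)\ \ge\ s-a-O(\lambda).$$
By (5.1), it follows that $g(1/p)\le a+O(\lambda)$ and $g(1/p^2)\le s+g(1/p)\le r/q$.

*Step 2: just below $\tau_1$.* Let $\tau_2=\tau_1-C_2\lambda/pr$, where $C_2$ is large and $C$ is much larger than $C_2$. The implicit constants below depend on neither. We have $\tau_2\ge1/p^2$. Put
$$G=g(\tau_2)-g(\tau_1),\qquad G'=g(p\tau_2)-g(1).$$
Convexity of $g(\tau)+g(p\tau)$ on $[1/p^2,1/p]$ gives
$$G+G'\le(\tau_1-\tau_2)\,\frac{p^2}{p-1}\cdot\frac rq\le\frac23C_2\lambda.\tag{5.2}$$

By Proposition 3.2, we can choose a new $x\in D$ with $(n_{\tau_2}-n'_{\tau_2})(x)\le a(\tau_2)+O(\lambda)$. Let $\tau$ increase from $\tau_2$ to $\tau_1$. As long as $n_\tau(x)-n_\tau(y)$ stays constant, we have $(n_\tau-n'_\tau)(x)\le a+G+O(\lambda)$, so $(**)$ continues to apply. The difference is therefore a constant integer on the whole interval. Rescale $x$ so that it is $0$.

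Put $\ell=n'_{\tau_1}(y)$. Since $a(\tau_2)\le a(\tau_1)$,
$$n'_{\tau_1}(x)\ge n'_{\tau_2}(x)\ge\ell+b-G-O(\lambda)>\ell.\tag{5.3}$$

Write $x=cy+x'$, with $x'\in D$ orthogonal to $y$ for $n'_{\tau_1}|_D$. By (5.3) we have $v(c)>0$, so $n_{\tau_1}(x')=n_{\tau_1}(y)$. Therefore $n'_{\tau_1}(x')\le n_{\tau_1}(y)-a(\tau_1)=\ell+b$. Proposition 3.2 gives
$$n'_{\tau_1}(x\wedge y)\le2\ell+b+O(\lambda).$$

The matrix $\wedge^2\varphi(Y)$ is divisible by $\varphi(E)^r$ over $\mathcal O$, and $v_\tau(\varphi E)=p\tau$ for $\tau\le\tau_1$. Hence
$$n'_{\tau_2}(x\wedge y)\le2\ell+b-C_2\lambda+O(\lambda).$$
On the other hand, (5.3) and $n'_{\tau_2}(y)=\ell-G'$ give
$$n'_{\tau_2}(x\wedge y)\ge2\ell+b-G-G'-O(\lambda).$$
For large $C_2$, these two bounds contradict (5.2). ∎

*Proof of Corollary 1.4.* The crystal $M$ has Hodge numbers $0,r$ and slopes $s,r-s$. So the weights of $T$ are $0,r$, and $a=0$. Theorem 1.3 gives $s=O(\lambda)$. ∎

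**Remark 5.2.** For odd $p$, the constant $1/p$ in Theorem 1.3 is optimal. Take $K=\mathbb Q_p$, $r\ge2p$ and $v(a_p)>\lfloor r/p\rfloor$ in Example 2.2. Bergdall–Levin [BL] construct a Breuil–Kisin module for this representation whose Frobenius matrix has a unit entry. If $p+1\nmid r$, the reduction is irreducible, even after restriction to $\mathrm{Gal}_{K(\varpi^{1/p^\infty})}$. Their lattice is then Galois stable, and it has $a=0$.
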